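\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbf N}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newc ommand{\CC}{\mathbf C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\go}{G^{(0)}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
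\DeclareMathOperator{\dist}{dist}

\title[AF-embeddability of groupoid $C^*$-algebras]{AF-embeddability of
groupoid $C^*$-algebras, with applications to higher-rank graphs and
Voiculescu's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the crossed product $C(X)\rtimes\ZZ^d$ of a compact
metrisable space embeds in an AF algebra. This happens if and only if it is
stably finite, and if and only if the action is a factor of a
zero-dimensional system with no non-zero positive coboundary. Our result
extends Pimsner's theorem for $d=1$, answers a question of Voiculescu, and
holds for all virtually polycyclic groups. We also show that
AF-embeddability, quasidiagonality and stable finiteness are equivalent for
the $C^*$-algebra of every row-finite higher-rank graph with no sources. Both
results rest on an embedding theorem for ample groupoids which allows large
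isotropy and does not require a faithful trace.
\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra is AF-embeddable if it is isomorphic to a subalgebra of an
approximately finite-dimensional (AF) algebra. Such an algebra is
quasidiagonal, and quasidiagonal algebras are stably finite. Blackadar and
Kirchberg asked whether these implications can be reversed for separable
nuclear $C^*$-algebras \cite{BK}. Much is known when there is a faithful
trace. A separable nuclear $C^*$-algebra which has a faithful tracial state
and satisfies the Universal Coefficient Theorem is quasidiagonal by work of
Tikuisis, White and Winter \cite{TWW}, and embeds in a simple AF algebra by
work of Schafhauser \cite{Sch20}.
\medskip

But non-simple stably finite algebras often have no faithful trace. The model
result in that situation is due to Pimsner \cite{Pim}: for a homeomorphism of
a compact metrisable space $X$, the crossed product $C(X)\rtimes\ZZ$ is
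AF-embeddable if and only if it is finite, and if and only if every point is
chain recurrent. Brown proved an analogue for automorphisms of AF algebras
\cite{Brown}. Voiculescu asked when $C(X)\rtimes\ZZ^2$ is AF-embeddable
\cite{Voi}. Matui treated certain $\ZZ^2$-actions \cite{Matui}, and Lin showed
that $C(X)\rtimes\ZZ^d$ embeds in a unital \emph{simple} AF algebra exactly
when there is an invariant probability measure of full support \cite{Lin}. To
our knowledge the question itself has remained open, even for the Cantor set.
We answer it in Theorem~\ref{thm-crossed} for every $X$ and every virtually
polycyclic group.
\medskip

The situation for graphs is similar. Schafhauser proved that the three
properties agree for $C^*$-algebras of directed graphs \cite{Sch15}. For a
$k$-graph, Clark, an Huef and Sims found a condition on the coordinate
matrices which is necessary for stable finiteness \cite{CaHS}. If the graph
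is cofinal, then their condition produces a faithful trace, and they deduced
quasidiagonality, and AF-embeddability for $k=2$; the restriction on $k$ was
removed in \cite{Sch20}. For $2$-graphs which are not cofinal, sufficient
conditions for stable finiteness are given in \cite{aHNS}.
Theorem~\ref{thm-kgraph} says that the matrix condition of \cite{CaHS}
characterises all three properties for every $k$, without cofinality.
\medskip

Our starting point is the method by which an Huef and Williams bound nuclear
dimension in \cite{aHW}. The dynamic asymptotic dimension of Guentner, Willett
and Yu \cite{GWY} is infinite as soon as an isotropy subgroup contains $\ZZ$.
In \cite[Theorem~5.4]{aHW}, building on \cite{CDaHGV}, it is therefore
computed in a homomorphic image of the groupoid, the quotient by the isotropy.
Covers and almost invariant partitions of unity are pulled back from there,
and the kernel of the homomorphism controls the resulting subgroupoids. We
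follow this plan in \S\ref{sec-isotropy}. The quotient by the isotropy need
not be \'etale in our examples (compare \cite[Example~2.3]{aHW}), so we first
enlarge the unit space and then pull back from a profinite action. The problem
is thereby reduced to principal ample groupoids of finite dynamic asymptotic
dimension, which we treat in \S\ref{sec-principal}.
\medskip

For nuclear dimension it is enough to add up the local approximations. For an
embedding they have to be glued together multiplicatively, and this is done
in \S\ref{sec-diagrams}. As in Berg's technique \cite{Berg}, we interpolate
slowly between representations of the local pieces. When many pieces overlap,
the homotopy groups of unitary groups can obstruct the interpolation. Our
main new observation, Lemma~\ref{lem-matrix}, is that the pieces and their
overlaps can all be compatibly enlarged to full matrix algebras. For matrix
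algebras the tensor flip gives an explicit interpolation, with a Lipschitz
constant that depends only on the dimension. The enlargement uses all possible
choices at once, an idea suggested by Gaifullin's resolution of cycles
\cite{Gai}. Contracting spaces of embeddings by a flip is familiar from the
theory of strongly self-absorbing algebras \cite{DP}.
\medskip

We apply these results to higher-rank graphs in \S\ref{sec-graphs}. In
\S\ref{sec-crossed} we pass to arbitrary compact metrisable spaces, by
constructing a zero-dimensional extension which inherits stable finiteness.

\section{Preliminaries}\label{sec-prelim}

All groupoids in this paper are second countable, locally compact, Hausdorff
and \emph{ample}, that is, \'etale with a basis of compact open bisections. A
groupoid is \emph{principal} if its isotropy subgroups are trivial. For
$K\subset G$ and $U\subset\go$ we put
$K|_U=\{\gamma\in K:r(\gamma),s(\gamma)\in U\}$. We refer to \cite{Sims} for
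groupoid $C^*$-algebras. In particular, every $*$-representation of $C_c(G)$
extends to $C^*(G)$, and if $G$ is principal, then every non-zero ideal of
$C^*_r(G)$ has non-zero intersection with $C_0(\go)$.

\begin{definition}[{\cite[Definition~5.1]{GWY}}]
A groupoid $G$ has \emph{dynamic asymptotic dimension at most $d$} if, for
each compact open $K\subset G$, the set $r(K)\cup s(K)$ is covered by open
sets $U_0,\dots,U_d$ such that each $K|_{U_i}$ generates a precompact
subgroupoid.
\end{definition}

A principal ample groupoid of finite dynamic asymptotic dimension is amenable
(see \cite[\S8]{GWY} or \cite[Corollary~5.6]{aHW}), so its full and reduced
$C^*$-algebras agree.

\begin{definition}
A \emph{coboundary} is an integer linear combination of functions
$1_{r(U)}-1_{s(U)}$, where $U$ is a compact open bisection. We say that $G$
has \emph{no positive coboundaries} if the only coboundary $f\geq0$ is $f=0$.
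We use the same words for an action on a zero-dimensional space, referring to
its transformation groupoid.
\end{definition}

This condition goes back to \cite{Brown}, and is studied for minimal groupoids
in \cite{RS}. We call a $C^*$-algebra stably finite if all projections in
matrix algebras over its unitisation are finite. The implications
\begin{equation}\label{eq-easy}
\begin{split}
C^*_r(G)\text{ is AF-embeddable}
&\Longrightarrow C^*_r(G)\text{ is quasidiagonal}\\
&\Longrightarrow C^*_r(G)\text{ is stably finite}\\
&\Longrightarrow G\text{ has no positive coboundaries}
\end{split}
\end{equation}
always hold. For the first two see \cite[Chapter~7]{BO}. For the last, a
non-zero coboundary $f\geq0$ is the rank function of a non-zero projection $p$
over $C_0(\go)$ with $[p]=0$ in $K_0(C_r^*(G))$, so that
$p\oplus1_m\sim1_m$ for some $m$.

We need an integer-valued version of the almost invariant partitions of unity
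of \cite[Proposition~7.1]{GWY}.

\begin{lemma}\label{lem-cover}
Let $G$ have compact unit space $X$ and dynamic asymptotic dimension at most
$d$. Let $K=K^{-1}\supset X$ be compact and open, and let $\rho\geq1$ be an
integer. Then there are compact open subgroupoids $H_0,\dots,H_d$ containing
$X$ and a locally constant map $\nu\colon X\to\NN^{d+1}$ such that
\begin{enumerate}
\item $\max_i\nu_i(x)=\rho+2$ for all $x\in X$;
\item $|\nu(r(\gamma))-\nu(s(\gamma))|_\infty\leq1$ for all $\gamma\in K$;
\item if $\gamma\in K$ and $\nu_i(r(\gamma)),\nu_i(s(\gamma))>0$, then
$\gamma\in H_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a cover $U_0,\dots,U_d$ of $X$ such that each $K^{2\rho+3}|_{U_i}$
generates a precompact subgroupoid $H_i'$. After shrinking, the $U_i$ are
clopen. Let $\dist(x,U_i)$ be the least $k$ with $x\in r(K^kU_i)$, or $\infty$
if there is none, and put $\nu_i(x)=\max\{0,\rho+2-\dist(x,U_i)\}$. Let
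$V_i=\{\nu_i>0\}=r(K^{\rho+1}U_i)$, and let $H_i$ be generated by the compact
open set $K_i=X\cup K|_{V_i}$. Then (a)--(c) hold.

Each point of $V_i$ is joined to $U_i$ by an element of $K^{\rho+1}$, and so
$H_i\subset X\cup K^{\rho+1}H_i'K^{\rho+1}$. Thus $H_i$ is covered by finitely
many bisections, say $m$. The partial products of a shortest word in $K_i$ are
distinct and have the same source. Hence $H_i=K_i^m$, which is compact and
open.
\end{proof}

Let $G$ be principal with compact unit space $X$, and let $H\supset X$ be a
compact open subgroupoid. An \emph{elementary algebra over $H$} is a
subalgebra of $C_c(G)$ spanned by a system of matrix units which are the
indicator functions of a finite partition of $H$ into compact open bisections.
Cutting $H$ into sufficiently fine towers, as in \cite[Lemma~3.4]{GPS}, shows
that \emph{every finite-dimensional space of locally constant functions
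supported in $H$ lies in an elementary algebra over $H$}.

We write $\cQ_0$ for the algebraic direct limit of the $M_{n!}$ under unital
embeddings, $\tr$ for its tracial state, and $\cQ$ for its completion. Matrix
algebras over $\cQ_0$ and non-zero corners of $\cQ_0$ are isomorphic to
$\cQ_0$. The commutant of a unital matrix subalgebra of $\cQ_0$ contains a
unital copy of every $M_k$.

\section{Diagrams of finite-dimensional \texorpdfstring{$C^*$}{C*}-algebras}
\label{sec-diagrams}

In this section every finite-dimensional $C^*$-algebra comes with a chosen
system of matrix units. A unital homomorphism is \emph{standard} if it takes
each matrix unit to a sum, possibly empty, of matrix units. Inclusions of
elementary algebras are standard. A \emph{diagram} $F$ over a finite poset $P$
consists of finite-dimensional algebras $F_p$ and standard homomorphisms
$\iota_{qp}\colon F_p\to F_q$, for $p\leq q$, which form a functor. It is a
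\emph{matrix diagram} if each $F_p$ is a full matrix algebra. A
\emph{morphism} of diagrams is a natural transformation consisting of standard
homomorphisms. A \emph{rational trace} on $F$ is a family of tracial states
$\tau_p$, rational on projections, with $\tau_q\iota_{qp}=\tau_p$. They need
not be faithful.

\begin{lemma}\label{lem-matrix}
Let $F$ be a diagram with a rational trace $\tau$. Then there are a matrix
diagram $M$ and a morphism $\alpha\colon F\to M$ with
$\tr\circ\alpha_p=\tau_p$ for all $p$.
\end{lemma}

\begin{proof}
Choose $N$ such that $N\tau_q$ is integer-valued on projections for all $q$. A
standard representation takes matrix units to partial permutation matrices. It
follows that each $F_q$ has a trace-preserving standard homomorphism to $M_N$,
and that any two are conjugate by a permutation matrix.

Fix $p\in P$ and such a homomorphism $\rho_p\colon F_p\to M_N$. For $q\geq p$,
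let $\Omega_q$ be the finite set of trace-preserving standard
$\rho\colon F_q\to M_N$ with $\rho\iota_{qp}=\rho_p$. By the previous
paragraph $\Omega_q$ is non-empty, and the group of permutation matrices
commuting with $\rho_p(F_p)$ acts transitively on it. For $p\leq q\leq q'$ the
restriction map $\Omega_{q'}\to\Omega_q$ is equivariant, and hence preserves
the uniform probability measures.

For $q\geq p$ put $F_q'=C(\Omega_q,M_N)$, with the trace given by the uniform
measure, and define $\beta_q\colon F_q\to F_q'$ by
$\beta_q(a)(\rho)=\rho(a)$. For the remaining $q$ put $F_q'=F_q$ and
$\beta_q=\mathrm{id}$. If $q\leq q'$, then the map $F_q'\to F_{q'}'$ is
induced by restriction when $q\geq p$, and is $\beta_{q'}\iota_{q'q}$
otherwise. These maps are standard and trace-preserving, they form a functor,
and $\beta\colon F\to F'$ is a trace-preserving morphism. Since
$\Omega_p=\{\rho_p\}$, we have $F_p'=M_N$.

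Now list $P$ so that smaller elements come first, and repeat the construction
for each element in turn. No step changes an algebra that was treated earlier,
so we end with a matrix diagram.
\end{proof}

Let $T$ be a compact convex polytope. A diagram \emph{on $T$} is a diagram
over the non-empty closed faces of $T$, ordered by reverse inclusion. So
$F_\sigma$ maps to $F_{\sigma'}$ when $\sigma'\subset\sigma$, and $F_T$ maps
to every $F_\sigma$.

\begin{definition}
A \emph{field} for a diagram $F$ on $T$ is a family of unital homomorphisms
$\phi^\sigma_t\colon F_\sigma\to\cQ_0$, for $t\in\sigma$, with values in a
common matrix subalgebra, such that
\begin{enumerate}
\item $\phi^\sigma_t=\phi^{\sigma'}_t\iota_{\sigma'\sigma}$ for
$t\in\sigma'\subset\sigma$, and
\item for some $L$ we have
$\|\phi^\sigma_t-\phi^\sigma_{t'}\|_{cb}\leq L|t-t'|$ for all $\sigma$ and all
$t,t'\in\sigma$.
\end{enumerate}
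Fields over a subcomplex of $T$, or with values in a finite direct sum of
copies of $\cQ_0$, are defined in the same way.
\end{definition}

We usually drop the superscript. Faces are connected, so
$\tr\circ\phi^\sigma_t$ does not depend on $t$. It defines a rational trace on
$F$, the \emph{trace of $\phi$}. Diagrams and fields on $T$ pull back to any
product $T\times T'$.

A field or function that we construct is called \emph{controlled} if its
Lipschitz constant is bounded in terms of $T$ and the Lipschitz constants of
the given fields, \emph{independently of the diagrams}. We write
$\phi\approx\psi$ if there is a controlled map $t\mapsto u_t$ from $T$ to the
unitaries of a matrix subalgebra of $\cQ_0$ such that
$\Ad u_t\circ\phi_t^\sigma=\psi_t^\sigma$ whenever $t\in\sigma$. We only ever
compose a bounded number of these equivalences. Notice that a bounded map on
$\partial\sigma$ which is Lipschitz on each face is Lipschitz on
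$\partial\sigma$, with a constant depending only on $\sigma$ and the given
bounds.

\begin{lemma}\label{lem-extend}
Let $M$ be a matrix diagram on $T$. Every field over a subcomplex of $T$,
possibly empty, extends to a controlled field over $T$.
\end{lemma}

\begin{proof}
We add one face at a time, in order of dimension. At a new vertex any unital
embedding will do. Suppose that $\phi$ has been defined over $\partial\sigma$,
with values in $M_N\subset\cQ_0$. Composing with the connecting maps gives a
controlled family $\phi_b\colon M_\sigma\to M_N$ for $b\in\partial\sigma$.
Choose a unital copy of $M_\sigma$ in the commutant of $M_N$, so that
$M_N\otimes M_\sigma\subset\cQ_0$. Let $f\in M_\sigma\otimes M_\sigma$ be the
self-adjoint unitary implementing the flip, and for $0\le s\le1$ put
\[
f_b=(\phi_b\otimes\mathrm{id})(f),\qquad
w(b,s)=\tfrac12(1+f_b)+\tfrac12e^{\pi is}(1-f_b).
\]
Since $\|f_b-f_{b'}\|\leq\|\phi_b-\phi_{b'}\|_{cb}$, the unitary-valued map
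$w$ is controlled. We have $w(b,0)=1$ and
$w(b,1)(\phi_b(a)\otimes1)w(b,1)^*=1\otimes a$.

Let $o$ be the barycentre of $\sigma$. For $t=(1-s)b+so$ define
\[
\phi^\sigma_t(a)=\Ad w(b,\min\{2s,1\})(\phi_b(a)\otimes1).
\]
This extends the given family and is constant where $s\geq1/2$. Where
$s\leq1/2$, both $b$ and $s$ are Lipschitz functions of $t$. So the extension
is controlled.
\end{proof}

\begin{lemma}\label{lem-transport}
Let $F$ be a diagram on $T$.
\begin{enumerate}
\item If $\phi$ is a field for the pullback of $F$ to $T\times[0,1]$, then
$\phi_{(\cdot,0)}\approx\phi_{(\cdot,1)}$.
\item If $\phi$ is a field for $F$, then $\phi\approx\psi$ for a controlled
field $\psi$ such that $\psi^T_t$ does not depend on $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), put $\delta=1/(2\dim T+2)$. After dividing $[0,1]$ into a controlled
number of intervals, it suffices to compare fields $\phi$ and $\psi$ with
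$\|\phi^\sigma_t-\psi^\sigma_t\|\leq\delta$ for all $t\in\sigma$. Using Haar
measure on the unitary group of $F_\sigma$, define
\[
P^\sigma_t(x)=\int\psi_t^\sigma(g)\,x\,\phi_t^\sigma(g)^*\,dg.
\]
This is a contractive projection onto the intertwiners from $\phi^\sigma_t$ to
$\psi^\sigma_t$. It is a controlled function of $t$, and
$\|P^\sigma_t(1)-1\|\leq\delta$.

We build a controlled map $t\mapsto x_t$ such that $P^\sigma_t(x_t)=x_t$ and
$\|x_t-1\|\leq(\dim\sigma+1)\delta$ for $t\in\sigma$. At a vertex take
$x_t=P^\sigma_t(1)$. If $x$ is defined on $\partial\sigma$, then there it
intertwines the representations of $F_\sigma$, by the compatibility of the
fields. So we may extend it by
\[
x_t=P^\sigma_t\bigl((1-s)x_b+s1\bigr)\quad\text{for }t=(1-s)b+so,
\]
and the extension has the required properties. Now $\|x_t-1\|\leq1/2$ on $T$,
and so $u_t=x_t(x_t^*x_t)^{-1/2}$ is a controlled family of unitary
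intertwiners.

For (b), fix $o\in T$, apply (a) to the constant diagram $F_T$ and the field
$(t,s)\mapsto\phi^T_{(1-s)t+so}$, and conjugate $\phi$ by the resulting
unitaries.
\end{proof}

\begin{lemma}\label{lem-sum}
Let $E=M^1\oplus\dots\oplus M^m$ be a direct sum of matrix diagrams on $T$. If
$\phi$ and $\psi$ are fields for $E$ with the same trace, then
$\phi\approx\psi$, with control independent of $m$.
\end{lemma}

\begin{proof}
If $m=1$, extend $\phi$ and $\psi$ from $T\times\{0,1\}$ to $T\times[0,1]$ by
Lemma~\ref{lem-extend}, and apply Lemma~\ref{lem-transport}(a). In general, by
Lemma~\ref{lem-transport}(b) we may assume that the images of the units of the
$M^j_T$ do not depend on $t$. They have the same traces for $\phi$ and $\psi$,
so after conjugating by a constant unitary they coincide. Apply the case $m=1$
in each non-zero corner and take the direct sum.
\end{proof}

\begin{prop}\label{prop-unique}
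Let $F$ be a diagram on $T$. For $i=0,1$, let $\alpha_i\colon F\to E^i$ be a
morphism into a finite direct sum of matrix diagrams, and let $\phi_i$ be a
field for $E^i$. If $\phi_0\alpha_0$ and $\phi_1\alpha_1$ have the same trace,
then $\phi_0\alpha_0\approx\phi_1\alpha_1$.
\end{prop}

\begin{proof}
Regard $E^0\leftarrow F\to E^1$ as one diagram over the product of the poset
of faces with a three-element poset. The traces of the fields give it a
rational trace. Lemma~\ref{lem-matrix} provides matrix diagrams $M,M^0,M^1$ on
$T$ and trace-preserving morphisms $\beta\colon F\to M$,
$\beta_i\colon E^i\to M^i$ and $\gamma_i\colon M\to M^i$ with
$\beta_i\alpha_i=\gamma_i\beta$. Choose controlled fields $\psi_i$ for $M^i$
by Lemma~\ref{lem-extend}. Lemma~\ref{lem-sum} gives
$\phi_i\approx\psi_i\beta_i$ and $\psi_0\gamma_0\approx\psi_1\gamma_1$. Hence
\[
\phi_0\alpha_0\approx\psi_0\gamma_0\beta\approx\psi_1\gamma_1\beta
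\approx\phi_1\alpha_1.\qedhere
\]
\end{proof}

\section{AF-embeddability of \texorpdfstring{$C^*$}{C*}-algebras of principal
groupoids}\label{sec-principal}

\begin{thm}\label{thm-principal}
Let $G$ be a principal ample groupoid with finite dynamic asymptotic dimension
and no positive coboundaries. Then $C_r^*(G)$ is AF-embeddable.
\end{thm}

\begin{proof}
We begin with the case where $X=\go$ is compact. Let $d$ be the dynamic
asymptotic dimension. All implied constants below depend only on $d$.

\emph{The target algebra.} Let $V$ be the quotient of $C(X,\ZZ)\otimes\QQ$ by
the span of the coboundaries. By hypothesis, no non-zero function $f\geq0$
vanishes in $V$. So the images of the non-negative functions form a proper
cone, which by Zorn's lemma lies in the positive cone of a total order on $V$.
With this order $V$ is a countable dimension group with order unit $[1]$. By
\cite{EHS} there is a unital AF algebra $B=\overline{\bigcup_kB_k}$, with
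increasing finite-dimensional unital subalgebras $B_k$, such that
$(K_0(B),[1_B])=(V,[1])$. We will embed $C^*_r(G)$ in $B\otimes\cQ$.

\emph{The diagrams.} Write the $*$-algebra $\cA$ of locally constant functions
in $C_c(G)$ as an increasing union of finite-dimensional self-adjoint
subspaces $\cA_n\ni1$. Choose increasing compact open sets $K_n=K_n^{-1}$ such
that $\cA_n$ is supported in $K_n$. Apply Lemma~\ref{lem-cover} to $K_n$ and
$\rho=2^n$ to get $H^n_i$ and $\nu^n$. Let $\Delta$ be the simplex with
vertices $0,\dots,d$. A non-empty set $S$ of vertices determines a face
$\Delta_S$ and a subgroupoid $H^n_S=\bigcap_{i\in S}H^n_i$.

For $v\in\nu^n(X)$ let $e_v$ be the indicator function of $\{\nu^n=v\}$. For
$\bv=(v,v')$ in the range of $(\nu^n,\nu^{n+1})$ define $e_\bv$ similarly. The
\emph{blocks} and \emph{fine blocks} of $a\in\cA_n$ are
\[
a_{vw}=e_vae_w\quad\text{and}\quad a_{\bv\bw}=e_\bv ae_\bw .
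\]
They vanish unless their two indices are at $\ell^\infty$-distance at most
$1$.

Working from the largest faces to the smallest, choose a diagram $D^n$ on
$\Delta\times\Delta$, whose connecting maps are inclusions, such that
$D^n_{S,S'}$ is an elementary algebra over $H^n_S\cap H^{n+1}_{S'}$ containing
all fine blocks of $\cA_n$ supported there. Having done this for every $n$,
choose in the same way diagrams $F^n$ on $\Delta$ such that $F^n_S$ is an
elementary algebra over $H^n_S$ containing all blocks of $\cA_n$ supported
there, and such that
\[
D^n_{S,S'}\subset F^n_S\cap F^{n+1}_{S'}\quad\text{for all }n,S,S'.
\]

\emph{The fields.} Sending a diagonal matrix unit $1_U$ to $[1_U]$ defines
compatible positive unital homomorphisms $K_0(F^n_S)\to V$. For fixed $n$ this
involves finitely many generators and relations, so these homomorphisms lift
to compatible positive unital homomorphisms
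$\kappa^n_S\colon K_0(F^n_S)\to K_0(B_{k_n})$ for some $k_n$. Each simple
summand $M_b$ of $B_{k_n}$ then gives a rational trace on $F^n$. For each
summand, map $F^n$ into a matrix diagram by Lemma~\ref{lem-matrix}, choose a
field for that diagram with values in $M_b\otimes\cQ_0$ by
Lemma~\ref{lem-extend}, and normalise it by Lemma~\ref{lem-transport}(b).

Taking the direct sum, we obtain an $O(1)$-Lipschitz field $\Phi^n$ for $F^n$
with values in $B_{k_n}\otimes\cQ_0$. Its traces are prescribed by $\kappa^n$,
and on $F^n_{\{0,\dots,d\}}$ it is independent of $t$. In particular, the
projections $\Phi^n(e_v)$, $\Phi^n(e_\bv)$ and $\Phi^{n+1}(e_\bv)$ do not
depend on $t$.

\emph{Approximate homomorphisms.} For $v\in\nu^n(X)$ define $t(v)\in\Delta$ by
\[
t(v)_i=(v_i-2)_+\Big/\sum_j(v_j-2)_+ .
\]
The denominator is at least $2^n$, so $|t(v)-t(w)|=O(2^{-n})|v-w|_\infty$. Put
$S(v,w)=\{i:v_i,w_i>0\}$. If $z\in\nu^n(X)$ is within distance $2$ of both $v$
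and $w$, then $t(z)\in\Delta_{S(v,w)}$. Moreover, a non-zero block $a_{vw}$
lies in $F^n_{S(v,w)}$ by Lemma~\ref{lem-cover}(c). So for such $z$ the element
$\Phi^n_{t(z)}(a_{vw})$ is defined, it lies in
$\Phi^n(e_v)(B\otimes\cQ)\Phi^n(e_w)$, and
\begin{equation}\label{eq-move}
\|\Phi^n_{t(z)}(a_{vw})-\Phi^n_{t(v)}(a_{vw})\|=O(2^{-n})\|a\|.
\end{equation}
Define a linear map $\pi_n\colon\cA_n\to B\otimes\cQ$ by summing over the
non-zero blocks:
\[
\pi_n(a)=\sum_{v,w}\Phi^n_{t(v)}(a_{vw}).
\]

A block matrix $(x_{vw})$ indexed by a subset of $\ZZ^m$, with $x_{vw}=0$ for
$|v-w|_\infty>2$, is a sum of $5^m$ diagonals. Hence
\begin{equation}\label{eq-band}
\|(x_{vw})\|\leq5^m\max\|x_{vw}\|.
\end{equation}
From \eqref{eq-move} with $z=w$ and \eqref{eq-band} we get
$\|\pi_n(a^*)-\pi_n(a)^*\|=O(2^{-n})\|a\|$. If $a,b,ab\in\cA_n$, then
\[
\pi_n(a)\pi_n(b)=\sum_{v,w,z}\Phi^n_{t(v)}(a_{vw})\Phi^n_{t(w)}(b_{wz}).
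\]
In each non-zero term, $v$ is within distance $2$ of $w$ and $z$. Replacing
$t(w)$ by $t(v)$ turns the sum into $\pi_n(ab)$. For given $v$ there are at
most $3^{d+1}$ choices of $w$, so \eqref{eq-move} and \eqref{eq-band} give
\[
\|\pi_n(a)\pi_n(b)-\pi_n(ab)\|=O(2^{-n})\|a\|\|b\|.
\]

\emph{Comparing consecutive stages.} Both $(t,t')\mapsto\Phi^n_t$ and
$(t,t')\mapsto\Phi^{n+1}_{t'}$ restrict to fields for $D^n$. The maps
$\kappa^n_S$ and $\kappa^{n+1}_{S'}$ induce the same map
$K_0(D^n_{S,S'})\to V$, and hence the same map into $K_0(B_k)$ for large $k$.
So on each summand of $B_k\otimes\cQ_0$ the two fields have the same trace. By
construction, each factors through an $O(1)$-Lipschitz field for a direct sum
of matrix diagrams. Proposition~\ref{prop-unique} now gives an
$O(1)$-Lipschitz map $u$ from $\Delta\times\Delta$ to the unitaries of
$B\otimes\cQ$ such that
\[
\Ad u_{(t,t')}\circ\Phi^n_t=\Phi^{n+1}_{t'}\quad\text{on }D^n_{S,S'},
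\quad\text{for }(t,t')\in\Delta_S\times\Delta_{S'}.
\]

For $\bv=(v,v')$ write $u_\bv=u_{(t(v),t(v'))}$. Every $u_{(t,t')}$ conjugates
$\Phi^n(e_\bv)$ to $\Phi^{n+1}(e_\bv)$, and so
$W_n=\sum_\bv u_\bv\Phi^n(e_\bv)$ is unitary. Let $a\in\cA_n$. A non-zero fine
block $a_{\bv\bw}$ lies in $D^n_{S(v,w),S(v',w')}$, and therefore
\begin{align*}
W_n\pi_n(a)W_n^*&=\sum_{\bv,\bw}u_\bv\Phi^n_{t(v)}(a_{\bv\bw})u_\bw^*,\\
\pi_{n+1}(a)&=\sum_{\bv,\bw}u_\bv\Phi^n_{t(v)}(a_{\bv\bw})u_\bv^*.
\end{align*}
Both sums are block matrices for the projections $\Phi^{n+1}(e_\bv)$, and
$\|u_\bv-u_\bw\|=O(2^{-n})$ in every non-zero term. By \eqref{eq-band},
\[
\|W_n\pi_n(a)W_n^*-\pi_{n+1}(a)\|=O(2^{-n})\|a\|.
\]

\emph{The embedding.} Put $U_n=W_{n-1}\cdots W_1$. The estimates above show
that $\pi(a)=\lim_nU_n^*\pi_n(a)U_n$ exists and defines a $*$-homomorphism
$\pi\colon\cA\to B\otimes\cQ$. If $a$ is supported in a bisection, then $a^*a$
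is a linear combination of orthogonal projections in $C(X)$, and so
$\|\pi(a)\|\leq\|a\|_\infty$. Hence $\pi$ extends to $C_c(G)$, and then to
$C^*(G)=C_r^*(G)$. If $U\subset X$ is non-empty and clopen, then $[1_U]\neq0$
in $V$, so $\pi_n(1_U)=\Phi^n(1_U)$ is a non-zero projection for large $n$.
Thus $\pi$ is injective on $C(X)$. Since $G$ is principal, $\pi$ is injective.

It remains to treat non-compact $\go$. As in \cite{aHW}, we use the Alexandrov
groupoid $G\cup\{\infty\}$, whose unit space is the one-point compactification
of $\go$. It is principal and ample. It has the same dynamic asymptotic
dimension as $G$, and its reduced $C^*$-algebra is the unitisation of
$C_r^*(G)$ \cite[Proposition~3.13 and Lemma~3.8]{CDaHGV}. Only a unit has been
added, so the coboundaries are unchanged, and the compact case applies.
\end{proof}

\section{AF-embeddability of \texorpdfstring{$C^*$}{C*}-algebras of groupoids
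with large isotropy subgroups}\label{sec-isotropy}

We call a groupoid \emph{approximately finite} if it is principal and each of
its compact subsets lies in a compact subgroupoid. A \emph{cocycle} is a
continuous homomorphism into a discrete group.

\begin{thm}\label{thm-main}
Let $G$ be an ample groupoid, let $\Gamma$ be a virtually polycyclic group,
and let $c\colon G\to\Gamma$ be a cocycle with approximately finite kernel.
The following are equivalent:
\begin{enumerate}
\item $C_r^*(G)$ is AF-embeddable;
\item $C_r^*(G)$ is quasidiagonal;
\item $C_r^*(G)$ is stably finite;
\item $G$ has no positive coboundaries.
\end{enumerate}
\end{thm}

The isotropy subgroups of such a $G$ can be arbitrary subgroups of $\Gamma$,
and they need not vary continuously. We prepare for the proof with two lemmas.

Let $Z$ be the profinite completion of $\Gamma$. Since $\Gamma$ is finitely
generated and residually finite, $Z$ is a compact metrisable zero-dimensional
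space on which $\Gamma$ acts freely. Every free action of a virtually
polycyclic group on such a space has finite dynamic asymptotic dimension
\cite[Theorem~1.3]{CJMST}. (For the profinite action of $\ZZ^k$ this is
elementary: colour large cubes periodically with $2^k$ colours.) Let
$\widetilde G=G\times Z$ be the ample groupoid with
\[
s(\gamma,z)=(s(\gamma),z),\qquad r(\gamma,z)=(r(\gamma),c(\gamma)z),\qquad
(\gamma,c(\eta)z)(\eta,z)=(\gamma\eta,z).
\]
The homomorphism $(\gamma,z)\mapsto(c(\gamma),z)$ from $\widetilde G$ to
$\Gamma\ltimes Z$ takes the place of the quotient map used in \cite{aHW}.

\begin{lemma}\label{lem-pullback}
The groupoid $\widetilde G$ is principal and has finite dynamic asymptotic
dimension.
\end{lemma}

\begin{proof}
If $(\gamma,z)$ is isotropy, then $c(\gamma)=e$ by freeness, and so $\gamma$
is a unit because $\ker c$ is principal.

Let $K=K^{-1}\subset G$ be compact and open with $s(K)\subset K$. We claim
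that for each $k$ there is a compact set $C_k\supset K$ containing every
product $\gamma_m\cdots\gamma_1$ of elements of $K$ for which the sequence
$c(\gamma_j\cdots\gamma_1)$, $0\leq j\leq m$, takes at most $k$ values. Take
$C_0=K$, and suppose that $C_{k-1}$ has been found. Cut such a product at the
indices where the value is $e$. In the interior of each piece at most $k-1$
values occur, so each piece lies in $C=KC_{k-1}K$. All pieces except possibly
the last lie in $\ker c$. So we can take $C_k=CH$, where $H$ is a compact
subgroupoid containing $C\cap\ker c$.

Let $d$ be the dynamic asymptotic dimension of $\Gamma\ltimes Z$. There are an
open cover $U_0,\dots,U_d$ of $Z$ and a finite set $E\subset\Gamma$ such that
each $(c(K)\times Z)|_{U_i}$ generates a subgroupoid of $\Gamma\ltimes Z$
contained in $E\times Z$. Then $(K\times Z)|_{\go\times U_i}$ generates a
subgroupoid of $\widetilde G$ contained in the compact set $C_{|E|}\times Z$.
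\end{proof}

\begin{lemma}\label{lem-cobound}
If $G$ has no positive coboundaries, then neither does $\widetilde G$.
\end{lemma}

\begin{proof}
Suppose that $f\geq0$ is a non-zero coboundary for $\widetilde G$. Every
compact open bisection of $\widetilde G$ is a finite disjoint union of sets
$U\times Z'$, where $U$ is a compact open bisection on which $c$ is constant
and $Z'$ is clopen. Haar measure on $Z$ is invariant and has full support. So
integrating $f$ over $Z$ gives a non-zero, non-negative function
\[
\sum_{j=1}^mx_j(1_{r(U_j)}-1_{s(U_j)})\quad\text{with }x_j\in\RR.
\]
After scaling, it is at least $1$ at some point. These conditions amount to
finitely many linear inequalities in the $x_j$ with integer coefficients, and
so they have a rational solution. Clearing denominators gives a non-zero
positive coboundary for $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
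By \eqref{eq-easy} we need only show that (d) implies (a). Composition with
the projection $\widetilde G\to G$ is a $*$-homomorphism
$C_c(G)\to C_c(\widetilde G)$, under which the regular representation at
$(x,z)$ restricts to the regular representation at $x$. Hence
$C_r^*(G)\subset C_r^*(\widetilde G)$. The latter is AF-embeddable by
Lemmas~\ref{lem-pullback} and~\ref{lem-cobound} and
Theorem~\ref{thm-principal}.
\end{proof}

Theorem~\ref{thm-main} applies to every action of $\Gamma$ on a
zero-dimensional compact metrisable space, because the kernel of the canonical
cocycle is the unit space.

\begin{example}
Let $Y\subset\{0,1\}^{\ZZ^d}$ consist of the configurations with at most $n$
ones in each cube of side $2^n$, for all $n\geq1$. The only invariant
probability measure is the point mass at $0$, so $C(Y)\rtimes\ZZ^d$ has no
faithful tracial state. A coboundary $f$ vanishes near $0$, and
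$\sum_\gamma f(\gamma y)=0$ for every finitely supported $y$. These $y$ are
dense in $Y$, so $f\geq0$ forces $f=0$. Thus $C(Y)\rtimes\ZZ^d$ is
AF-embeddable.
\end{example}

\section{Application to \texorpdfstring{$C^*$}{C*}-algebras of higher-rank
graphs}\label{sec-graphs}

We use the conventions of \cite{KP}. The coordinate matrices of a $k$-graph
$\Lambda$ are given by $A_i(v,w)=|v\Lambda^{e_i}w|$, and $\ZZ\Lambda^0$ is the
group of finitely supported integer-valued functions on the vertices.

\begin{thm}\label{thm-kgraph}
Let $\Lambda$ be a row-finite $k$-graph with no sources. The following are
equivalent:
\begin{enumerate}
\item $C^*(\Lambda)$ is AF-embeddable;
\item $C^*(\Lambda)$ is quasidiagonal;
\item $C^*(\Lambda)$ is stably finite;
\item $\bigl(\sum_{i=1}^k(1-A_i^t)\ZZ\Lambda^0\bigr)\cap\NN\Lambda^0=\{0\}$.
\end{enumerate}
\end{thm}

\begin{proof}
By \cite{KP}, $C^*(\Lambda)\cong C_r^*(G_\Lambda)$ for the ample groupoid
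\[
G_\Lambda=\{(x,m-n,y):x,y\in\Lambda^\infty,\ m,n\in\NN^k,\
\sigma^mx=\sigma^ny\}.
\]
The kernel of the cocycle $(x,l,y)\mapsto l$ is principal. Each of its compact
subsets lies in a compact subgroupoid
$\{(x,0,y):x,y\in U,\ \sigma^nx=\sigma^ny\}$ with $U$ compact and open. By
Theorem~\ref{thm-main} it remains to see that (d) holds if and only if
$G_\Lambda$ has no positive coboundaries.

Let $R=\sum_i(1-A_i^t)\ZZ\Lambda^0$. This group is generated by the elements
$\delta_v-\sum_{e\in v\Lambda^{e_i}}\delta_{s(e)}$. The map
$\delta_v\mapsto1_{Z(v)}$ is injective, preserves positivity and takes $R$
into the coboundaries. So (d) holds if there are no positive coboundaries.

Conversely, $C_c(\Lambda^\infty,\ZZ)$ is the direct limit over $n$ of the free
abelian groups on the cylinder functions $1_{Z(\lambda)}$ with
$\lambda\in\Lambda^n$. So $1_{Z(\lambda)}\mapsto\delta_{s(\lambda)}+R$ defines
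a homomorphism into $\ZZ\Lambda^0/R$. It vanishes on coboundaries, because
every compact open bisection is a finite disjoint union of basic sets
$Z(\lambda,\mu)$ with $s(\lambda)=s(\mu)$. A non-zero $f\geq0$ is a non-empty
sum of cylinder functions, and so it maps to the class of a non-zero element
of $\NN\Lambda^0$. If (d) holds, this class is not zero, and $f$ is not a
coboundary.
\end{proof}

\section{AF-embeddability of crossed products}\label{sec-crossed}

We now drop the assumption that the space is zero-dimensional. The case
$\Gamma=\ZZ^2$ of the next theorem answers Voiculescu's question.

\begin{thm}\label{thm-crossed}
Let a virtually polycyclic group $\Gamma$ act on a compact metrisable space
$X$. The following are equivalent:
\begin{enumerate}
\item $C(X)\rtimes\Gamma$ is AF-embeddable;
\item $C(X)\rtimes\Gamma$ is quasidiagonal;
\item $C(X)\rtimes\Gamma$ is stably finite;
\item $X$ is a factor of a zero-dimensional compact metrisable $\Gamma$-space
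with no positive coboundaries.
\end{enumerate}
\end{thm}

We start by describing the extension. Fix a continuous surjection
$q\colon C\to X$ from the Cantor set, and put
\begin{equation}\label{eq-Y}
Y=\{y\in C^\Gamma:q(y_\gamma)=\gamma q(y_e)\text{ for all }\gamma\},\qquad
(\lambda y)_\gamma=y_{\gamma\lambda}.
\end{equation}
Then $\pi(y)=q(y_e)$ is a factor map with fibres
$\pi^{-1}(x)=\prod_\gamma q^{-1}(\gamma x)$.

By \cite[Theorem~4.28]{Rag}, $\Gamma$ has a subgroup $\Lambda$ of finite index
which is a lattice in a simply connected solvable Lie group $L$. Then
$\Lambda$ is torsion-free and cocompact, and $L$ is homeomorphic to $\RR^d$
for some $d$. For $\Gamma=\ZZ^d$ we take $\Lambda=\ZZ^d$ and $L=\RR^d$. Given
a second countable locally compact $\Lambda$-space $W$, put
$M(W)=(W\times L)/\Lambda$. Green's imprimitivity theorem \cite{Green},
Connes' Thom isomorphism \cite{Connes} and the Chern character give an
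isomorphism
\begin{equation}\label{eq-chern}
K_0(C_0(W)\rtimes\Lambda)\otimes\QQ\cong
\bigoplus_{j\equiv d\ (\mathrm{mod}\ 2)}H^j_c(M(W);\QQ),
\end{equation}
which is natural for proper equivariant maps and for inclusions of open
invariant sets. Here and below we use sheaf cohomology, for which we refer to
\cite{Bredon}.

\begin{lemma}\label{lem-cohomology}
Let $X_0\subset X$ be closed and $\Lambda$-invariant, and let
$Y_0=\pi^{-1}(X_0)$. Then $\pi^*\colon H^j(M(X_0);\QQ)\to H^j(M(Y_0);\QQ)$ is
surjective for $j<d$.
\end{lemma}

\begin{proof}
A $\Lambda$-equivariant sheaf on $X_0$ pulls back to $X_0\times L$ and descends
to $M(X_0)$. This operation is exact, and we suppress it from the notation.
Let $\cS=\pi_*\QQ$. The fibres of $\pi$ are compact and zero-dimensional, so
the higher direct images vanish and $H^j(M(Y_0);\QQ)=H^j(M(X_0);\cS)$. It
therefore suffices to show that $H^j(M(X_0);\cS/\QQ)=0$ for $j<d$.

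For finite $T\subset\Gamma$, let $\cS_T\subset\cS$ be the subsheaf of
functions which on each fibre depend only on the coordinates in $T$. Put
\[
\cS^k=\sum_{|T|\leq k}\cS_T\quad\text{and}\quad
\cG_T=\cS_T\Big/\sum_{T'\subsetneq T}\cS_{T'}.
\]
The stalk of $\cS$ at $x$ is the tensor product over $\gamma$ of the unital
algebras of locally constant functions on $q^{-1}(\gamma x)$. Splitting off
the constants in each factor, we see on stalks that $\cS^0=\QQ$, that
$\cS=\bigcup_k\cS^k$, and that the natural map
$\bigoplus_{|T|=k}\cG_T\to\cS^k/\cS^{k-1}$ is an isomorphism.

Let $k\geq1$. Since $\Lambda$ is torsion-free, it permutes the $k$-element
subsets of $\Gamma$ freely. Let $\cG$ be the sum of the $\cG_T$ over a set of
orbit representatives. On $M(X_0)$, the sheaf $\cS^k/\cS^{k-1}$ is then the
direct image with proper supports of the pullback of $\cG$ under the covering
map $X_0\times L\to M(X_0)$. Hence
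\[
H^j(M(X_0);\cS^k/\cS^{k-1})=H^j_c(X_0\times\RR^d;\cG)=H^{j-d}(X_0;\cG),
\]
which is zero for $j<d$. By induction the same vanishing holds for
$\cS^k/\QQ$. It holds for $\cS/\QQ$ because cohomology on a compact Hausdorff
space commutes with direct limits.
\end{proof}

An invariant Radon measure $\mu$ on a $\Lambda$-space $W$, composed with the
canonical expectation, gives a densely defined trace $\tau_\mu$ on
$I=C_0(W)\rtimes\Lambda$. For precompact open $U\subset W$ it is bounded on
$I_U=\overline{C_0(U)IC_0(U)}$. Since $K_0(I)=\varinjlim_UK_0(I_U)$, it induces
a homomorphism $\tau_\mu\colon K_0(I)\to\RR$.

We will use the following comparison theorem, where $\precsim$ is Cuntz
subequivalence and $d_\tau(a)=\lim_m\tau(a^{1/m})$. Let $I$ be exact and let
$a,b$ be positive matrices over $I\otimes\cQ$, with $b$ full. If
$d_\tau(a)<1$ for every lower semicontinuous trace with $d_\tau(b)=1$, then
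$a\precsim b$. This combines \cite[Theorem~4.5]{Ror} and
\cite[Proposition~6.2]{ERS} with Haagerup's theorem that quasitraces on exact
$C^*$-algebras are traces (see \cite{Haa} and \cite[Remark~2.29]{BlK}).

\begin{lemma}\label{lem-infinite}
Suppose that $\Lambda$ acts freely on $X$, and put $A=C(X)\rtimes\Lambda$. Let
$W\subset X$ be a non-empty open invariant set which is covered by the
translates of a compact subset of $W$, and put $I=C_0(W)\rtimes\Lambda$.
Suppose that $\xi\in K_0(I)$ vanishes in $K_0(A)$, and that $\tau_\mu(\xi)>0$
for every non-zero invariant Radon measure $\mu$ on $W$. Then $A$ is not
stably finite.
\end{lemma}

\begin{proof}
Choose a precompact open $U\subset W$ such that $\Lambda U=W$ and $\xi$ comes
from $K_0(I_U)$. Write $\xi=[p]-[p_0]$, where $p_0\in M_n(\CC)$ and
$p-p_0\in M_n(I_U)$, and regard both projections as elements of $M_n(A)$.
After adding a common summand $1_m$ with $m\geq1$, we may assume that
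$p\sim p_0$ in $M_n(A)$. Choose $h,h'\in C_c(W)$ with values in $[0,1]$ such
that $h=1$ on $U$ and $h'=1$ on $\supp h$. Then $h$ acts as a unit on $p-p_0$,
and so it commutes with $p$ and $p_0$.

Every compact subset of $W$ is covered by finitely many translates of $U$. So
the invariant Radon measures with $\int h'\,d\mu=1$ form a vaguely compact
set, on which $\mu\mapsto\tau_\mu(p-p_0)$ is continuous and positive. Hence
there is an integer $N\geq2$ such that
\begin{equation}\label{eq-gap}
(N-1)\tau_\mu(\xi)>(n+1)\int h'\,d\mu\geq(n+1)d_{\tau_\mu}(h)
\end{equation}
for all non-zero invariant $\mu$. Put $a_k=(h-k/N)_+$ and $b_k=(k/N-h)_+$, and
let
\[
a=h\oplus\bigoplus_{k=1}^{N-1}a_{k-1}p_0\quad\text{and}\quad
b=\bigoplus_{k=1}^{N-1}a_kp.
\]
These are positive matrices over $I$. The element $b$ is full because $a_1$ is
one of its summands.

Let $\tau$ be a lower semicontinuous trace with $d_\tau(b)=1$. Then $\tau$ is
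finite on $a_1$, and hence on $C_c(W)$. Since the action is free, $\tau$ agrees
on every $I_{U'}$ with $\tau_\mu$ for a non-zero invariant Radon measure
$\mu$. For $k<N$ we have $a_k^{1/m}(p-p_0)\to p-p_0$, and so
$d_\tau(a_kp)=d_\tau(a_kp_0)+\tau_\mu(\xi)$. Telescoping and \eqref{eq-gap}
give
\[
d_\tau(b)-d_\tau(a)\geq(N-1)\tau_\mu(\xi)-d_\tau(hp_0)-d_\tau(h)>0.
\]
Thus $a\precsim b$ over $I\otimes\cQ$.

For $1\leq k<N$ we have $b_k+a_{k-1}\geq1/N$, $b_ka_k=0$ and $b_kp_0=b_kp$.
Hence $p_0\precsim b_kp\oplus a_{k-1}p_0$ and $b_kp\oplus a_kp\precsim p$. In
the Cuntz semigroup of $A\otimes\cQ$ we obtain
\[
(N-1)[p_0]+[h]\leq\sum_{k=1}^{N-1}[b_kp]+[a]\leq\sum_{k=1}^{N-1}[b_kp]+[b]
\leq(N-1)[p]=(N-1)[p_0].
\]
As $h\neq0$, the projection $p_0\otimes1_{N-1}$ is infinite
\cite[Lemma~3.1]{KR}. So $A\otimes\cQ$ is not stably finite. It is an inductive
limit of matrix algebras over $A$, and therefore $A$ is not stably finite.
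\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crossed}]
We know that (a) implies (b) and that (b) implies (c). A factor map induces an
inclusion of crossed products, so (d) implies (a) by Theorem~\ref{thm-main}.

Assume (c), and let $Z$ be the profinite completion of $\Gamma$. Then
$C(X\times Z)\rtimes\Gamma$ is an inductive limit of matrix algebras over the
subalgebras $C(X)\rtimes\Gamma'$, where $\Gamma'$ is normal and of finite
index. So it is stably finite, and after replacing $X$ by $X\times Z$ we may
assume that the action is free. We show that the space $Y$ of \eqref{eq-Y} has
no positive coboundaries for $\Lambda$. This is enough: by
Theorem~\ref{thm-main}, $C(Y)\rtimes\Lambda$ is then stably finite, hence so is
$C(Y)\rtimes\Gamma\subset M_{[\Gamma:\Lambda]}(C(Y)\rtimes\Lambda)$, and
\eqref{eq-easy} gives (d).

Suppose that $f\geq0$ is a non-zero coboundary for $\Lambda$, and let
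\[
Y_0=\{y\in Y:f(\lambda y)=0\text{ for all }\lambda\in\Lambda\}.
\]
We claim that $Y_0$ is a union of fibres of $\pi$. Let $y\in Y_0$, and let
$y'\in Y$ differ from $y$ in finitely many coordinates. Each $g\in C(Y,\ZZ)$
depends on finitely many coordinates, so
$\lambda\mapsto g(\lambda y')-g(\lambda y)$ has finite support, and its sum is
unchanged when $g$ is translated. For the coboundary $f$ this sum is therefore
zero. Since $f\geq0$, we get $y'\in Y_0$. Such points $y'$ are dense in the
fibre through $y$, and $Y_0$ is closed, which proves the claim.

Put $X_0=\pi(Y_0)$, $W=X\setminus X_0$ and $W'=\pi^{-1}(W)=\Lambda\supp f$.
Then $W$ is non-empty, open and covered by the translates of $\pi(\supp f)$.
The function $f$ defines a class $[f]\in K_0(C_0(W')\rtimes\Lambda)$ which
vanishes in $K_0(C(Y)\rtimes\Lambda)$. Let $\eta_j\in H^j_c(M(W');\QQ)$ be its
components under \eqref{eq-chern}. They are zero for $j>d$, because $M(W')$
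has dimension $d$. Each $\eta_j$ vanishes in $H^j(M(Y);\QQ)$, and so it is in
the image of the connecting map $\delta$ from $H^{j-1}(M(Y_0);\QQ)$. For
$j\leq d$, Lemma~\ref{lem-cohomology} now gives
$\zeta_j\in H^{j-1}(M(X_0);\QQ)$ with
\[
\eta_j=\delta\pi^*\zeta_j=\pi^*\delta\zeta_j.
\]
The classes $\delta\zeta_j\in H^j_c(M(W);\QQ)$ vanish in $H^j(M(X);\QQ)$.
Using \eqref{eq-chern} again, and multiplying by a suitable integer, we find
$\xi\in K_0(C_0(W)\rtimes\Lambda)$ and $m\geq1$ such that $\pi^*\xi=m[f]$ and
$\xi$ vanishes in $K_0(C(X)\rtimes\Lambda)$.

Let $\mu$ be a non-zero invariant Radon measure on $W$. If $\theta$ is a Borel
section of $q$, then $x\mapsto(\theta(\gamma x))_\gamma$ is an equivariant
Borel section of $\pi$. It carries $\mu$ to an invariant Radon measure $\mu'$
on $W'$ with $\pi_*\mu'=\mu$. Since $W'=\Lambda\supp f$,
\[
\tau_\mu(\xi)=\tau_{\mu'}(\pi^*\xi)=m\int f\,d\mu'>0.
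\]
By Lemma~\ref{lem-infinite}, the subalgebra $C(X)\rtimes\Lambda$ of
$C(X)\rtimes\Gamma$ is not stably finite. This contradicts (c).
\end{proof}

\begin{remark}
The Lipschitz constants in \S\ref{sec-diagrams} grow with the dimension of the
polytope, so our argument does not cover arbitrary amenable groups.
Lemma~\ref{lem-matrix} uses that the connecting maps are standard, so it also
does not cover twisted groupoids or arbitrary actions of $\ZZ^d$ on AF
algebras.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Berg} I.~D. Berg, On approximation of normal operators by weighted
shifts, \emph{Michigan Math. J.} \textbf{21} (1974).

\bibitem{BK} B.~Blackadar and E.~Kirchberg, Generalized inductive limits of
finite-dimensional $C^*$-algebras, \emph{Math. Ann.} \textbf{307} (1997).

\bibitem{BlK} E.~Blanchard and E.~Kirchberg, Non-simple purely infinite
$C^*$-algebras: the Hausdorff case, \emph{J. Funct. Anal.} \textbf{207} (2004).

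\bibitem{Bredon} G.~E. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{Brown} N.~P. Brown, AF embeddability of crossed products of AF
algebras by the integers, \emph{J. Funct. Anal.} \textbf{160} (1998).

\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CaHS} L.~O. Clark, A.~an Huef and A.~Sims, AF-embeddability of
$2$-graph algebras and quasidiagonality of $k$-graph algebras,
\emph{J. Funct. Anal.} \textbf{271} (2016).

\bibitem{CJMST} C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob,
Borel asymptotic dimension and hyperfinite equivalence relations,
\emph{Duke Math. J.} \textbf{172} (2023).

\bibitem{Connes} A.~Connes, An analogue of the Thom isomorphism for crossed
products of a $C^*$-algebra by an action of $\RR$, \emph{Adv. Math.}
\textbf{39} (1981).

\bibitem{CDaHGV} K.~Courtney, A.~Duwenig, M.~C. Georgescu, A.~an Huef and
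M.~G. Viola, Alexandrov groupoids and the nuclear dimension of twisted
groupoid $C^*$-algebras, \emph{J. Funct. Anal.} \textbf{286} (2024).

\bibitem{DP} M.~Dadarlat and U.~Pennig, A Dixmier--Douady theory for strongly
self-absorbing $C^*$-algebras, \emph{J. Reine Angew. Math.} \textbf{718} (2016).

\bibitem{EHS} E.~G. Effros, D.~E. Handelman and C.-L. Shen, Dimension groups
and their affine representations, \emph{Amer. J. Math.} \textbf{102} (1980).

\bibitem{ERS} G.~A. Elliott, L.~Robert and L.~Santiago, The cone of lower
semicontinuous traces on a $C^*$-algebra, \emph{Amer. J. Math.} \textbf{133}
(2011).

\bibitem{Gai} A.~A. Gaifullin, The manifold of isospectral symmetric
tridiagonal matrices and realization of cycles by aspherical manifolds,
\emph{Proc. Steklov Inst. Math.} \textbf{263} (2008).

\bibitem{GPS} T.~Giordano, I.~Putnam and C.~Skau, Affable equivalence
relations and orbit structure of Cantor dynamical systems, \emph{Ergodic
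Theory Dynam. Systems} \textbf{24} (2004).

\bibitem{Green} P.~Green, The local structure of twisted covariance algebras,
\emph{Acta Math.} \textbf{140} (1978).

\bibitem{GWY} E.~Guentner, R.~Willett and G.~Yu, Dynamic asymptotic dimension:
relation to dynamics, topology, coarse geometry, and $C^*$-algebras,
\emph{Math. Ann.} \textbf{367} (2017).

\bibitem{Haa} U.~Haagerup, Quasitraces on exact $C^*$-algebras are traces,
\emph{C. R. Math. Acad. Sci. Soc. R. Can.} \textbf{36} (2014).

\bibitem{aHNS} A.~an Huef, A.~C.~S. Ng and A.~Sims, Stably finite extensions
of rank-two graph $C^*$-algebras, \emph{J. Operator Theory} \textbf{90} (2023).

\bibitem{aHW} A.~an Huef and D.~P. Williams, Nuclear dimension of groupoid
$C^*$-algebras with large abelian isotropy, with applications to
$C^*$-algebras of directed graphs and twists, arXiv preprint, 2024.

\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, Non-simple purely infinite
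$C^*$-algebras, \emph{Amer. J. Math.} \textbf{122} (2000).

\bibitem{KP} A.~Kumjian and D.~Pask, Higher rank graph $C^*$-algebras,
\emph{New York J. Math.} \textbf{6} (2000).

\bibitem{Lin} H.~Lin, AF-embeddings of the crossed products of AH-algebras by
finitely generated abelian groups, \emph{Int. Math. Res. Pap.} (2008).

\bibitem{Matui} H.~Matui, AF embeddability of crossed products of AT algebras
by the integers and its application, \emph{J. Funct. Anal.} \textbf{192} (2002).

\bibitem{Pim} M.~V. Pimsner, Embedding some transformation group
$C^*$-algebras into AF-algebras, \emph{Ergodic Theory Dynam. Systems}
\textbf{3} (1983).

\bibitem{Rag} M.~S. Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer, 1972.

\bibitem{RS} T.~Rainone and A.~Sims, A dichotomy for groupoid $C^*$-algebras,
\emph{Ergodic Theory Dynam. Systems} \textbf{40} (2020).

\bibitem{Ror} M.~R{\o}rdam, The stable and the real rank of
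$\mathcal Z$-absorbing $C^*$-algebras, \emph{Internat. J. Math.} \textbf{15}
(2004).

\bibitem{Sch15} C.~Schafhauser, AF-embeddings of graph $C^*$-algebras,
\emph{J. Operator Theory} \textbf{74} (2015).

\bibitem{Sch20} C.~Schafhauser, Subalgebras of simple AF-algebras,
\emph{Ann. of Math.} \textbf{192} (2020).

\bibitem{Sims} A.~Sims, Hausdorff \'etale groupoids and their $C^*$-algebras,
in \emph{Operator algebras and dynamics: groupoids, crossed products, and
Rokhlin dimension}, Birkh\"auser, 2020.

\bibitem{TWW} A.~Tikuisis, S.~White and W.~Winter, Quasidiagonality of nuclear
$C^*$-algebras, \emph{Ann. of Math.} \textbf{185} (2017).

\bibitem{Voi} D.~Voiculescu, Around quasidiagonal operators, \emph{Integral
Equations Operator Theory} \textbf{17} (1993).

\end{thebibliography}
\end{document}
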